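\documentclass[a4paper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsthm,amssymb,amsmath}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{corol}{Corollary}
\newtheorem{defi}{Definition}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\ovl}[1]{\overline{#1}}
\newcommand{\nm}[1]{\lVert #1\rVert}

\title{Word Problems of Fan-Out Two:\\ a Muller--Schupp Theorem for Tree-Adjoining Grammars}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We classify the finitely generated groups whose word problem is generated by a multiple context-free grammar of fan-out two. They are the groups having a subgroup of finite index that is a free product of copies of $\bbZ$ and $\bbZ^2$. Nothing is assumed about torsion, presentations or accessibility.

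It follows that the word problem of a group is a tree-adjoining language, or equivalently a linear indexed language, if and only if the group is virtually free. This answers the linear case of a question of Gilman and Shapiro.
\end{abstract}

\section{Introduction}

Context-free grammars capture exactly the \textbf{virtually free groups}, \textit{i.e.} the groups with a free subgroup of finite index. Here, a finitely generated group is described by its \textbf{word problem}, the language of the words over its generators that represent the identity. This theorem is due to Muller and Schupp~\cite{MS}. For groups with torsion, their proof needed a hypothesis called \textit{accessibility}, which Dunwoody~\cite{Dun} later established for all finitely presented groups.

Gilman and Shapiro~\cite{GS} asked whether \textit{indexed} grammars capture any further group. They showed that the answer is negative for accessible groups and a restricted class of deterministic nested stack automata. The question has remained open even for the \textbf{linear indexed languages}. These are also the \textbf{tree-adjoining languages} and the languages of head grammars~\cite{VW}. Kanazawa and Salvati~\cite{KaS} proved that the word problem of $\bbZ^2$ is not one of them.

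Tree-adjoining languages are generated by the \textbf{multiple context-free (MCF) grammars} of \textbf{fan-out two}~\cite{SMFK}, whose nonterminals derive pairs of words. These grammars do capture new groups, since Salvati~\cite{Sal} showed that they generate the word problem of $\bbZ^2$. Ho~\cite{Ho} treated $\bbZ^n$ with a larger fan-out, and Kropholler and Spriano~\cite{KrS} proved that, for each fan-out, the class of groups is closed under graphs of groups with finite edge groups. On the negative side, Gilman, Kropholler and Schleimer~\cite{GKS} excluded, for every fan-out, the nilpotent groups that are not virtually abelian, the fundamental groups of hyperbolic 3-manifolds of finite volume and certain right-angled Artin groups (see also~\cite{DEFL}). These results concern particular families of groups. They give no classification, even in fan-out two.

\subsubsection*{Contributions}

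We prove two characterizations, valid for every finitely generated group $G$.
\begin{itemize}
\item The word problem of $G$ has fan-out two iff $G$ is virtually a free product of finitely many copies of $\bbZ$ and $\bbZ^2$ (Theorem~\ref{thMain}). Thus, the known constructions give all the examples.
\item The word problem of $G$ is a tree-adjoining language iff $G$ is virtually free (Theorem~\ref{thTAG}).
\end{itemize}
The main tool is a pair of \textit{commuting subgroups} attached to each node of a derivation. We control them by their growth, which does not require them to have elements of infinite order. Finite presentability, and hence accessibility, is then deduced from the grammar.

Some ingredients adapt earlier ideas. Lemma~\ref{lemMilnor} extends a counting argument of Milnor~\cite{Mil}, and Lemma~\ref{lemNorm} uses semilinearity against distortion as in~\cite{GKS}. Commuting sets of fast growth were used as an obstruction, for another class of languages, by Goodman and Shapiro~\cite{GoS}.

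\subsubsection*{Outline}

The ideas are presented informally in \S~\ref{secInformal}. Grammars and the subgroups of a node are defined in \S~\ref{secGrammars}. Abelian subgroups are studied in \S~\ref{secAbelian} and commuting subgroups in \S~\ref{secLarge}. In \S~\ref{secClass}, we describe the parts of a loop that stay far from the rest of it, and we deduce both theorems.

\section{Informal Discussion}
\label{secInformal}

\subsection{Short Chords and Parallelograms}

A word representing the identity is a loop in the Cayley graph. In a context-free derivation of this loop, a node produces one factor. Any other word derived from the same nonterminal can replace it, so all these words have the same value. The two ends of the factor are therefore at bounded distance. These \textit{short chords} triangulate the loop, and this is why the group resembles a tree.

In fan-out two, a node produces two factors $u$ and $v$ of a loop $x\,u\,h\,v\,y$. Their values need not be bounded. For instance, in $\bbZ^2=\langle a,b\rangle$, a node may produce the sides $a^n$ and $a^{-n}$ of the rectangle $a^nb^ma^{-n}b^{-m}$. However, the pair $(u,v)$ and its surroundings $(x,h,y)$ can be replaced \textit{independently}, and they alternate along the loop. This forces the effects of the two kinds of replacement to commute. So each node yields either two short chords or two infinite subgroups that commute.

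\subsection{The Role of Torsion}

We would like two such subgroups to determine a line or a plane. A priori, they could instead be infinite torsion groups, perhaps not finitely generated, with very few elements in each ball.

The grammar prevents this. Our subgroups are generated by quotients of elements of context-free sets. Such a subgroup is either finitely generated or \textit{large}, meaning that it has superpolynomially many elements in the ball of radius $R$. Now, a node cuts a loop in four places, and a loop of polynomial length has only polynomially many such cuts. If we build a loop from random elements of a large subgroup, each used twice, then no node can separate the two uses of an element. Commutation allows us to interlace these elements so that four cuts are not enough.

Once this is known, a part of a loop that has no short chord to the rest must follow a virtually abelian subgroup. In a one-ended group, every geodesic is such a part, except near its ends. So the group has polynomial growth.

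\section{Grammars of Fan-Out Two}
\label{secGrammars}

\subsection{Groups and Loops}

Let $G$ be a group with a finite generating set $\Sigma$ closed under inverses. A word $w$ has \textbf{length} $|w|$ and \textbf{value} $\ovl w\in G$. We write $\nm g$ for the least length of a word of value $g$, $d(g,g')=\nm{g^{-1}g'}$ and $B(n)=\{g \mid \nm g\leqslant n\}$. A \textbf{loop} is a word of value $1$. Its \textbf{positions} are $0,\ldots,|w|$, and $g_i$ denotes the value of its prefix of length $i$.

We use the following known results.
\begin{description}
\item[(R1)] The MCF languages of fan-out two are closed under rational transductions, in particular under inverse homomorphisms and intersection with regular languages. Their Parikh images are semilinear~\cite{SMFK}. So having a word problem of fan-out two does not depend on $\Sigma$, and it passes to finitely generated subgroups and to overgroups of finite index.
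\item[(R2)] If, for some $k$ and infinitely many $n$, the ball of radius $n$ of a finitely generated group has at most $n^k$ elements, then the group is virtually nilpotent~\cite{Gro,DW}.
\item[(R3)] A finitely presented group is the fundamental group of a finite graph of groups with finite edge groups and finitely generated vertex groups having at most one end~\cite{Dun}.
\item[(R4)] The word problem of $\bbZ^2$ has fan-out two~\cite{Sal}, and this property is preserved by free products~\cite{KrS}.
\item[(R5)] The tree-adjoining languages include the context-free ones, have fan-out two and are closed under inverse homomorphisms~\cite{SMFK,Vij}. The language MIX of the words over $\{a,b,c\}$ with equally many occurrences of each letter is not tree-adjoining~\cite{KaS}.
\end{description}

\subsection{Pairs and Frames}

A \textbf{grammar of fan-out two} has a start symbol $S$, which derives words, and other nonterminals, which derive pairs of words. It has finitely many rules, of the forms
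$$A(\alpha_1,\alpha_2)\leftarrow B_1(X_1,Y_1),\ldots,B_m(X_m,Y_m)
\qquad
S(\alpha)\leftarrow B_1(X_1,Y_1),\ldots,B_m(X_m,Y_m),$$
where $m\geqslant 0$ and $\alpha,\alpha_1,\alpha_2$ are words over $\Sigma$ and the variables. A rule is applied by substituting for each $(X_j,Y_j)$ a pair derived from $B_j$.

A nonterminal of fan-out one is represented with an empty second component. We may assume that each variable occurs exactly once on the left~\cite{SMFK}. By adding copies of the nonterminals with swapped components, we may assume that $X_j$ occurs before $Y_j$. We also assume that every nonterminal occurs in some derivation of a word.

\medskip
\textit{Until \S~\ref{subsecMain}, we fix such a grammar generating the loops of $G$.} Let $r\geqslant 2$ bound, for every rule, the sum of $m$ and the number of letters on the left.
\medskip

Consider a derivation tree of a loop $w$ and a non-root node $\nu$ labelled by $A$. It yields a factorization $w=x\,u\,h\,v\,y$, where $(u,v)$ is derived at $\nu$. We call $(u,v)$ a \textbf{pair} of $A$ and $(x,h,y)$ a \textbf{frame} of $A$. The four positions delimiting $u$ and $v$ are the \textbf{cuts} of $\nu$. The letters of $u$ and $v$ are \textbf{inside} $\nu$, and the others are \textbf{outside}.

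Any pair of $A$ in any frame of $A$ gives a loop. We fix a \textbf{base pair} $(u_A,v_A)$ and a \textbf{base frame} $(x_A,h_A,y_A)$ for each $A$. Then
\begin{equation}\label{eqPar}
\ovl u\;\ovl{h_A}\;\ovl v\;\ovl{y_Ax_A}=1
\qquad\text{and}\qquad
\ovl h\;\ovl{v_A}\;\ovl{yx}\;\ovl{u_A}=1 .
\end{equation}
We write $U_A$ for the set of the values $\ovl u$ over all pairs of $A$, and $H_A$ for the set of the values $\ovl h$ over all frames of $A$.

\begin{lem}\label{lemMark}
Let $\ell\geqslant2$, and let at least $r\ell$ letters of a loop be marked. Every derivation of this loop has a non-root node with at least $\ell$ and fewer than $r\ell$ marked letters inside.
\end{lem}

\begin{proof}
Take a lowest node producing at least $r\ell$ marked letters. By the choice of $r$, one of its children produces at least $\ell$ of them.
\end{proof}

\begin{lem}\label{lemCF}
Each of $U_A$ and $H_A$ is the set of values of a context-free language.
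\end{lem}

\begin{proof}
If two loops differ only within one factor, then the two versions of that factor have the same value. So, when a factor of a loop contains both components of a node, we may replace them by the base pair without changing the value of the factor.

We define a context-free grammar with nonterminals $A^1,A^2,A^h$ for each $A\neq S$. For a rule with head $A$, consider the word $\alpha_1\,\square\,\alpha_2$. If the head is $S$, consider $\alpha$ instead. Given a factor $\beta$ of this word, define $\beta'$ as follows:
\begin{itemize}
\item if both $X_j$ and $Y_j$ occur in $\beta$, replace them by $u_{B_j}$ and $v_{B_j}$;
\item replace every remaining $X_j$ by $B_j^1$, every remaining $Y_j$ by $B_j^2$, and $\square$ by $A^h$.
\end{itemize}
The productions are $A^1\to\alpha_1'$, $A^2\to\alpha_2'$ and $B_j^h\to\beta_j'$, where $\beta_j$ is the factor strictly between $X_j$ and $Y_j$.

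The nonterminal occurrences in $\beta'$ stand for distinct children or for the frame of the parent, and these can be chosen independently. By induction on derivations in the two grammars, $A^1$ and $A^2$ generate the values of the first and second components of the pairs of $A$. By induction on the depth of a node, $A^h$ generates $H_A$.
\end{proof}

\subsection{The Two Subgroups of a Node}

Let $w=p\,a\,q$ be a loop. The \textbf{change} caused by replacing the factor $a$ with $a'$ is $\ovl p\,\ovl{a'}\,\ovl a^{\,-1}\ovl p^{\,-1}$. When several disjoint factors are replaced at once, the value of the new word is the product of their changes, from left to right.

For a non-empty $X\subseteq G$, let $D(X)$ be the subgroup generated by the $g'g^{-1}$ with $g,g'\in X$. Fixing $g$ gives the same subgroup. If $D(X)$ is finite, so is $X$.

\begin{defi}
Let $\nu$ be a non-root node labelled by $A$, with factorization $x\,u\,h\,v\,y$. We set
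$$K_\nu=\ovl x\,D(U_A)\,\ovl x^{\,-1}\qquad\text{and}\qquad J_\nu=\ovl{xu}\,D(H_A)\,\ovl{xu}^{\,-1}.$$
The node $\nu$ is \textbf{flat} if both subgroups are infinite.
\end{defi}

Thus, $K_\nu$ is generated by the changes at $u$ when the pair is replaced, and $J_\nu$ by the changes at $h$ when the frame is replaced.

\begin{lem}\label{lemComm}
\begin{enumerate}
\item $K_\nu$ is also generated by the changes at $v$.
\item If $i$ is a cut of $\nu$, then $g_i^{-1}K_\nu g_i$ is one of four subgroups depending only on $A$.
\item Every element of $K_\nu$ commutes with every element of $J_\nu$.
\end{enumerate}
\end{lem}

\begin{proof}
Replacing the pair gives a loop. So, if the change at $u$ is $k$, the change at $v$ is $k^{-1}$. This proves~1. The four subgroups in~2 are then generated by the elements $\ovl{u'}\,\ovl u^{\,-1}$, $\ovl u^{\,-1}\ovl{u'}$, $\ovl{v'}\,\ovl v^{\,-1}$ and $\ovl v^{\,-1}\ovl{v'}$ respectively, where $(u,v)$ and $(u',v')$ range over the pairs of $A$.

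Let a replacement of the frame cause the changes $a,j,b$ at $x,h,y$. Then $ajb=1$. Replacing the pair as well gives $a\,k\,j\,k^{-1}b=1$. Hence $kjk^{-1}=j$.
\end{proof}

\section{Abelian Subgroups}
\label{secAbelian}

\subsection{The Stable Norm}

The \textbf{stable norm} of $g\in G$ is $\tau(g)=\lim_n\nm{g^n}/n$. It is invariant under conjugation. On a subgroup isomorphic to $\bbZ^k$, it is homogeneous and subadditive, so it extends to a seminorm on $\bbR^k$.

\begin{lem}\label{lemNorm}
On every subgroup $\bbZ^k$ of $G$, this seminorm is a norm whose unit ball is a polytope. In particular, $\tau(t)>0$ whenever $t$ has infinite order.
\end{lem}

\begin{proof}
Add to $\Sigma$ a disjoint alphabet $\Delta$ representing a basis of $\bbZ^k$ and its inverses. Applying (R1) to the loops in $\Delta^*\Sigma^*$ shows that
$$M=\{(z,n)\in\bbZ^k\times\bbN \mid z\text{ is the value of a word of }\Sigma^n\}$$
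is semilinear. Let $(z_j,n_j)$ range over the periods of its finitely many linear parts. We have $\tau(z_j)\leqslant n_j$. Since balls are finite, $n_j=0$ implies $z_j=0$.

Let $\Pi$ be the convex hull of $0$ and the $z_j/n_j$ with $n_j>0$. Then $\tau\leqslant1$ on $\Pi$. Conversely, for $z\in\bbZ^k$, we have $(nz,\nm{nz})\in M$, so $nz$ is at bounded distance from $\nm{nz}\,\Pi$. Dividing by $n$ gives $z\in\tau(z)\,\Pi$. By homogeneity and density of the rational points, $\Pi$ is the unit ball.
\end{proof}

\begin{corol}\label{corNilp}
Every finitely generated virtually nilpotent subgroup of $G$ is virtually abelian.
\end{corol}

\begin{proof}
Otherwise, it has a torsion-free nilpotent subgroup that is not abelian. That subgroup has a central commutator $c=[a,b]\neq1$. Then $c^{n^2}=[a^n,b^n]$, so $\tau(c)=0$.
\end{proof}

This corollary is already in~\cite{GKS}.

\subsection{The Rank Is at Most Two}

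We use a polygonal version of a \textit{skew loop}, a closed space curve without parallel tangents~\cite{GhS}.

\begin{lem}\label{lemRank}
$G$ has no subgroup isomorphic to $\bbZ^3$.
\end{lem}

\begin{proof}
By (R1), we may assume that $G=\bbZ^3$ and that $\Sigma$ contains the letters $e_1,\ldots,e_6$ of values
$$(1,0,3),\quad(0,1,-1),\quad(-1,1,3),\quad(-1,0,-1),\quad(0,-1,3),\quad(1,-1,-1).$$
The word $e_1^n\,e_2^{3n}\,e_3^n\,e_4^{3n}\,e_5^n\,e_6^{3n}$ is a loop. The projections of the $e_j$ on the first two coordinates divide the plane into six sectors. Let $f$ be the function that is linear on each sector and whose graph contains the $e_j$. We have $f(p)+f(-p)=2$ at each of the six projections.

Take $n=r\ell$ and mark every letter. Lemma~\ref{lemMark} gives a pair $(u,v)$ with $\ell\leqslant|u|+|v|<n$. Each of $u,v$ uses at most two consecutive $e_j$. So $\ovl u=(p,f(p))$ and $\ovl v=(q,f(q))$, with $f(p)+f(-p)=2|u|$ and $f(q)+f(-q)=2|v|$.

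By~\eqref{eqPar}, $p+q$ and $f(p)+f(q)$ are bounded independently of $\ell$. Since $f$ is Lipschitz, so are $|u|$ and $|v|$. This is impossible for large $\ell$.
\end{proof}

\section{Large Subgroups and Commutation}
\label{secLarge}

\subsection{A Growth Dichotomy}

\begin{defi}
A subgroup $K$ of $G$ is \textbf{large} if, for every $k$, we have $|K\cap B(n)|\geqslant n^k$ for all sufficiently large $n$.
\end{defi}

If $K$ is finitely generated, its own ball of radius $n$ lies in $B(cn)$ for some constant $c$. So, by (R2) and Corollary~\ref{corNilp}, \textit{a finitely generated subgroup is large or virtually abelian}.

\begin{lem}\label{lemMilnor}
If $X$ is the set of values of a non-empty context-free language, then $D(X)$ is finitely generated or large.
\end{lem}

\begin{proof}
Take a grammar for this language with $q$ nonterminals, all useful, and productions $N\to N'N''$ or $N\to a$, where $a$ is a letter or is empty. Let $X_N$ be the set of values of $N$, let $D_N=D(X_N)$ and fix $b_N\in X_N$. The $D_N$ form the least family of subgroups such that:
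\begin{itemize}
\item for $N\to a$, $D_N$ contains $\ovl a\,b_N^{-1}$;
\item for $N\to N'N''$, $D_N$ contains $b_{N'}b_{N''}b_N^{-1}$, $D_{N'}$ and $b_{N'}D_{N''}b_{N'}^{-1}$.
\end{itemize}
Indeed, they satisfy these conditions. Minimality follows by induction on derivations from
$$g'g''b_N^{-1}=(g'b_{N'}^{-1})\cdot b_{N'}(g''b_{N''}^{-1})b_{N'}^{-1}\cdot(b_{N'}b_{N''}b_N^{-1}).$$

Let $D_N^0$ be generated by the individual elements listed above. Let $D_N^{n+1}$ be generated by $D_N^n$ and by $D_{N'}^n$ and $b_{N'}D_{N''}^nb_{N'}^{-1}$ for all $N\to N'N''$. Then $D_N=\bigcup_nD_N^n$, and $D_N^n$ is generated by finitely many elements of norm $O(n+1)$. If at some step no subgroup grows, then none grows later, and $D(X)$ is finitely generated.

Otherwise, for each $n$, some $D_N$ grows in $m\geqslant n/q$ of the first $n$ steps. It therefore contains elements $z_1,\ldots,z_m$ of norm $O(n)$, none of which lies in the subgroup generated by the previous ones. The $2^m$ products $z_1^{\varepsilon_1}\cdots z_m^{\varepsilon_m}$ with $\varepsilon_j\in\{0,1\}$ are distinct, as one sees from the last index at which two of them differ. Since $N$ is useful, $D_N$ is conjugated into $D(X)$ by a fixed element. So $D(X)$ has at least $2^{n/q}$ elements of norm $O(n^2)$ for every $n$, and it is large.
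\end{proof}

With Lemma~\ref{lemCF}, this yields:

\begin{corol}\label{corDicho}
Each of $K_\nu$ and $J_\nu$ is finite, or is large, or has an element of infinite order.
\end{corol}

\subsection{Generic Loops}

We now build loops from a fixed finite number of \textbf{symbols}. Given $R$, each symbol stands for a non-trivial element of norm at most $R$ in a prescribed large subgroup, spelled as a fixed shortest word. Each symbol occurs exactly twice in the loop, once inverted. The rest of the loop consists of a fixed number of words of length $O(R^2)$ that do not depend on the symbols.

\begin{lem}\label{lemGeneric}
For all large $R$, the symbols can be chosen so that the following holds at every non-root node of every derivation of the loop. If neither occurrence of a symbol has a cut in its interior, then both occurrences are inside or both are outside.
\end{lem}

\begin{proof}
Draw the symbols independently and uniformly. A cut is either at a boundary between the constituent words, or at some offset in the interior of one of them. So the four cuts have a number of possible descriptions that is polynomial in $R$.

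Fix a description, a nonterminal, and a symbol for which this description violates the claim. That symbol occurs exactly once in the first equation of~\eqref{eqPar}. Once the other symbols are drawn, at most one choice of it satisfies the equation. The number of choices is superpolynomial in $R$, so a union bound concludes.
\end{proof}

In the next two proofs, the loop is divided into \textbf{rows} of $n$ \textbf{cells}. The sign $\prod^\uparrow$ denotes a row with cells $j=1,\ldots,n$, and $\prod^\downarrow$ a row with cells $j=n,\ldots,1$. A \textbf{column} is a maximal set of cells linked by shared symbols. Given a node, a column is \textbf{clean} if none of its cells has a cut in its interior. At most four columns are not clean. With symbols chosen as in Lemma~\ref{lemGeneric}, a clean column is entirely inside or entirely outside.

\begin{prop}\label{propLL}
Two large subgroups of $G$ cannot commute elementwise.
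\end{prop}

\begin{proof}
Suppose they do. With symbols $a_j,c_j$ in the first subgroup and $b_j,e_j$ in the second, the word
$$\Big(\prod\nolimits^{\uparrow}a_j\Big)\Big(\prod\nolimits^{\downarrow}a_j^{-1}b_j\Big)\Big(\prod\nolimits^{\uparrow}b_j^{-1}c_j\Big)\Big(\prod\nolimits^{\downarrow}c_j^{-1}e_j\Big)\Big(\prod\nolimits^{\uparrow}e_j^{-1}\Big)$$
is a loop. Each column has one cell in each of the five rows.

Take $n=5r+5$, choose the symbols by Lemma~\ref{lemGeneric} and mark the first letter of each cell of the first row. Lemma~\ref{lemMark} gives a node with at least five marked letters on each side. Some clean column is then inside and another is outside. So each of the five rows has a cut in its interior, whereas there are only four cuts.
\end{proof}

\begin{prop}\label{propLT}
A large subgroup of $G$ cannot centralize an element $t$ of infinite order.
\end{prop}

\begin{proof}
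Suppose it does. Spell $t$ as a fixed word, set $Q=R^2$ and take all symbols in the large subgroup. Then $w_aw_bw_c$ is a loop, where
\begin{gather*}
w_a=\Big(\prod\nolimits^{\uparrow}a_jt^{2Q}\Big)\Big(\prod\nolimits^{\downarrow}a_j^{-1}\Big),\qquad
w_b=\Big(\prod\nolimits^{\uparrow}b_jt^{-Q}\Big)\Big(\prod\nolimits^{\downarrow}b_j^{-1}\Big),\\
w_c=\Big(\prod\nolimits^{\uparrow}c_jt^{-Q}\Big)\Big(\prod\nolimits^{\downarrow}c_j^{-1}\Big).
\end{gather*}
Each of the three words has a \textit{first} and a \textit{second} row, and each column has two cells. The \textbf{charge} of a cell is its exponent of $t$ divided by $Q$, hence $2$, $-1$ or $0$.

Take $\ell$ large, $n=8r\ell$, and then $R$ large. Choose the symbols by Lemma~\ref{lemGeneric}. Mark the first letter of each cell $a_jt^{2Q}$ with $n/8<j\leqslant3n/8$. Lemma~\ref{lemMark} gives a node with at least $\ell$ marked letters on each side. Discard the columns that are not clean, and let $s_1,s_2,s_3,s_4$ be the total charges of the remaining cells of $u,h,v,yx$. We write $\approx$ for equality up to an absolute constant, independent of $\ell$.

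\smallskip\noindent\textit{Opposite factors.}
Up to two partial words at its ends, $u$ is a product of symbols and copies of $t^{\pm1}$. Let $m$ be the exponent sum of these copies, so that $|m-s_1Q|\leqslant8Q$. The symbols commute with $t$. Hence, for fixed $n$ and $R\to\infty$,
$$\nm{\ovl u}=\nm{t^m}+O(R)=\tau(t)\,|m|+o(Q).$$
The same estimate holds for $h$, $v$ and $yx$. As $\tau(t)>0$, \eqref{eqPar} gives
\begin{equation}\label{eqCharge}
|s_1|\approx|s_3|,\qquad|s_2|\approx|s_4|,\qquad\text{and we also have}\qquad s_1+s_2+s_3+s_4\approx0 .
\end{equation}

\smallskip\noindent\textit{Both sides have a large charge in absolute value.}
A \textbf{switch} is a place where two cyclically consecutive remaining cells lie on different sides. There are at most four switches. Each switch within a first row has a \textit{mirror} in the corresponding second row. The first row of $w_a$ has a switch in the marked range, say after cell $j$, so $n/4\leqslant2j\leqslant3n/4$. At most one other switch lies within a first row.
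\begin{itemize}
\item If there is none, each of $w_b$ and $w_c$ lies on one side. The inside charge is then $\approx\pm2j$ modulo $n$.
\item If it lies in $w_a$, one side consists exactly of the columns between the two switches. Its charge is at least $2(\ell-4)$.
\item If it lies in $w_b$ or $w_c$, one side consists exactly of the columns of $w_a$ after $j$ and of some columns of that other word. Up to a constant, its charge is at least $2(n-j)-n\geqslant n/4$.
\end{itemize}
For large $\ell$, this excludes $s_1\approx-s_3$ and $s_2\approx-s_4$. By~\eqref{eqCharge}, we get $s_1\approx s_3\approx-s_2\approx-s_4$, and these four numbers are non-zero. In particular, the four cuts are four distinct switches.

\smallskip\noindent\textit{Heights.}
The \textbf{height} of a cut is the total charge before it. We have just shown that opposite cuts have the same height, up to a constant. Along the three first rows, the height goes from $0$ to $2n$, from $2n$ to $n$ and from $n$ to $0$. It is constant along the second rows.

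Our switch has height $\approx2j$ and its mirror has height $\approx2n$. So the cut opposite to our switch lies within the first row of $w_a$ or of $w_c$. Its mirror is the fourth cut, which must have height $\approx2n$. This excludes $w_c$. But two cuts in the first row of $w_a$, with their mirrors in the second row, are consecutive and not opposite. This is a contradiction.
\end{proof}

\begin{corol}\label{corCent}
A finitely generated subgroup of $G$ that centralizes an element of infinite order is virtually abelian.
\end{corol}

\begin{proof}
By Proposition~\ref{propLT}, it is not large.
\end{proof}

\subsection{Classes and Flats}
\label{subsecFlats}

For $s,t$ of infinite order, we write $s\sim t$ if some non-zero powers of $s$ and $t$ commute. If $s\sim t\sim s'$, then some powers of $s$ and $s'$ centralize a common power of $t$, so $s\sim s'$ by Corollary~\ref{corCent}. Thus $\sim$ is an equivalence relation. The group $G$ acts by conjugation on its \textbf{classes}, and we write $E(\kappa)$ for the stabilizer of a class $\kappa$.

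\begin{lem}\label{lemStab}
Every finitely generated subgroup $P$ of $E(\kappa)$ is virtually abelian.
\end{lem}

\begin{proof}
By Lemma~\ref{lemRank}, we can choose a free abelian subgroup $\Lambda$ of maximal rank among those whose non-trivial elements lie in $\kappa$. Let $s\in\kappa$. A power of $s$ centralizes a subgroup of finite index of $\Lambda$. By maximality, a non-zero power of $s$ lies in $\Lambda$.

So each element of $E(\kappa)$ conjugates a subgroup of finite index of $\Lambda$ into $\Lambda$. This defines a linear action of $E(\kappa)$ on $\Lambda\otimes\bbR$ that preserves $\tau$. By Lemma~\ref{lemNorm}, its image is finite. The kernel $P_0$ of the action of $P$ thus has finite index in $P$ and is finitely generated. Each generator of $P_0$ centralizes a subgroup of finite index of $\Lambda$. So $P_0$ centralizes an element of infinite order, and Corollary~\ref{corCent} applies.
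\end{proof}

\begin{lem}\label{lemClass}
Let two infinite subgroups, each of the form $K_\nu$ or $J_\nu$, commute elementwise. Then both have elements of infinite order, and all these elements lie in one class.
\end{lem}

\begin{proof}
If one of them were large, the other would contradict Corollary~\ref{corDicho} by Propositions~\ref{propLL} and~\ref{propLT}. So both have elements of infinite order. Those of the first commute with those of the second, and $\sim$ is transitive.
\end{proof}

In particular, a flat node $\nu$ has a well-defined \textbf{class}, which contains the elements of infinite order of $K_\nu$ and $J_\nu$. By Lemma~\ref{lemComm}, there is a finite set $T$ of elements of infinite order with the following property. For every flat node of class $\kappa$ and each of its cuts $i$, the point $g_i$ belongs to
$$\Omega_\kappa=\{g\in G\mid gtg^{-1}\in\kappa\text{ for some }t\in T\}.$$

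Given $\delta$, join two points of $\Omega_\kappa$ by an edge when their distance is at most $\delta$. A connected component of the resulting graph is a \textbf{$\delta$-flat}.

\begin{lem}\label{lemFlats}
For each $\delta$, only finitely many $\delta$-flats contain $1$, and every $\delta$-flat is a left translate of one of them. Each $\delta$-flat is a graph of polynomial growth that becomes simply connected once its cycles of some bounded length are filled.
\end{lem}

\begin{proof}
We have $g\,\Omega_\kappa=\Omega_{g\kappa g^{-1}}$, and $1\in\Omega_\kappa$ only if $\kappa$ meets $T$. This gives the first claim.

Let $F$ be a component of $\Omega_\kappa$ and $P$ its stabilizer in $E(\kappa)$. Suppose that $g,g'\in F$ belong to $\Omega_\kappa$ by means of the same $t\in T$. Then $g'g^{-1}$ lies in $E(\kappa)$ and maps $g$ to $g'$, so it lies in $P$. Thus $P$ acts freely on the vertices of the connected, locally finite graph $F$, with at most $|T|$ orbits. So $P$ is finitely generated and quasi-isometric to $F$. By Lemma~\ref{lemStab}, $P$ is virtually abelian. It therefore has polynomial growth and is finitely presented, which gives the second claim.
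\end{proof}

\section{Isolated Intervals and the Classification}
\label{secClass}

\subsection{Branches and Gaps}

Fix a derivation of a loop $w$, which we now read cyclically. A \textbf{branch} at a node $\mu$ is either a child $\nu$ of $\mu$ or, if $\mu$ is not the root, the frame of $\mu$. A child has the two factors $u,v$ and the group $K_\nu$. The frame has the two factors $h,yx$ and the group $J_\mu$. A branch is \textbf{finite} or \textbf{infinite} according to its group.

The cyclic word $w$ consists of the factors of the branches at $\mu$ and of the letters of the rule applied at $\mu$, in an order prescribed by that rule. Two branches \textbf{cross} if their factors alternate in this order.

By~\eqref{eqPar}, the values of the factors of finite branches range over a finite set. Let $C_0\geqslant1$ bound their norms, as well as those of the $\ovl{u_A}$, $\ovl{v_A}$, $\ovl{h_A}$ and $\ovl{y_Ax_A}$. We set
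$$C=(2r+2)\,C_0\qquad\text{and}\qquad L=(r+1)(2C+1).$$

\begin{lem}\label{lemGap}
\begin{enumerate}
\item The groups of two crossing branches commute elementwise.
\item Let $\mathcal B$ be a connected component of the crossing relation on the infinite branches at $\mu$. Call \textbf{gaps} the parts of $w$ between cyclically consecutive factors of members of $\mathcal B$. Every infinite branch outside $\mathcal B$ has both factors in one gap, and the value of each gap has norm at most $C$.
\end{enumerate}
\end{lem}

\begin{proof}
1. One of the two branches is a child $\nu$. Exactly one factor of the other lies in the middle word $h$ of $\nu$. Replacing the other branch gives a new frame of $\nu$, and the change at $h$ is the change at that factor. By Lemma~\ref{lemComm}, the group of the other branch is contained in $J_\nu$, so it commutes with $K_\nu$.

2. An infinite branch outside $\mathcal B$ crosses no member of $\mathcal B$. So each member lies on one side of it, and by connectedness they all lie on the same side. Its two factors are therefore in one gap. Replace every such branch by its base pair or base frame. Each replacement gives a loop and affects only one gap, so it preserves the values of the gaps. Afterwards, a gap consists of at most $2r+2$ words with values of norm at most $C_0$.
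\end{proof}

\subsection{Isolated Intervals Follow Flats}

\begin{defi}
\begin{itemize}
\item An interval $I$ of positions of a loop is \textbf{isolated} if, for every $i\in I$ and every position $j$, $d(g_i,g_j)\leqslant C$ implies $|i-j|\leqslant C$.
\item A non-root node \textbf{splits} $I$ if more than $2C$ letters of $I$ are inside it and more than $2C$ are outside it.
\end{itemize}
\end{defi}

The letters of $I$ are those between its first and last positions. A subinterval of an isolated interval is isolated.

\begin{lem}\label{lemSplit}
A node $\nu$ that splits an isolated interval $I$ is flat and has a cut in $I$.
\end{lem}

\begin{proof}
One of $u,v$ contains more than $C$ letters of $I$, but not all of them. So one of its ends lies in $I$. By isolation, its value has norm greater than $C$. Hence $K_\nu$ is infinite.

Suppose that $J_\nu$ is finite. Then $\ovl h$ and $\ovl{uhv}=\ovl{yx}^{\,-1}$ have norm at most $C$. Since $|uhv|>C$, neither end of $uhv$ lies in $I$. As $uhv$ contains letters of $I$, it contains all of them. So $h$ contains more than $2C$ letters of $I$, but not all. One of its ends lies in $I$, which contradicts isolation.
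\end{proof}

\begin{lem}\label{lemSame}
All the nodes that split an isolated interval $I$ have the same class.
\end{lem}

\begin{proof}
Identify each non-root node with the edge to its parent. If two edges split $I$, so does every edge on the path between them, because each side of that edge contains a side of one of the two. It is thus enough to consider two splitting edges that meet at a node $\mu$. They correspond to two branches $\beta,\beta'$ at $\mu$, which are infinite by Lemma~\ref{lemSplit}.

Let $\mathcal B$ be the component of $\beta$, and suppose $\beta'\notin\mathcal B$. By Lemma~\ref{lemGap}, one gap contains both factors of $\beta'$. This gap and its complement each contain more than $2C$ letters of $I$. So one of its ends is a position $i\in I$. Its other end $j$ satisfies $d(g_i,g_j)\leqslant C$, hence $|i-j|\leqslant C$. But then the gap or its complement has at most $C$ letters, a contradiction.

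So $\beta$ and $\beta'$ are linked by a chain of crossing infinite branches. By Lemmas~\ref{lemGap} and~\ref{lemClass}, the elements of infinite order of their groups lie in one class.
\end{proof}

\begin{prop}\label{propIsol}
Let $I$ be an isolated interval with at least $L$ letters. There is a class $\kappa$ such that every subinterval of $I$ with $L$ letters contains a position $i$ with $g_i\in\Omega_\kappa$.
\end{prop}

\begin{proof}
Fix a derivation of the loop. Mark the letters of the subinterval and apply Lemma~\ref{lemMark} with $\ell=2C+1$. We obtain a node that splits the subinterval, and hence splits $I$. By Lemma~\ref{lemSplit}, it is flat and has a cut in the subinterval. By Lemma~\ref{lemSame}, its class does not depend on the subinterval.
\end{proof}

From now on, \textbf{flat} means $4L$-flat. Successive positions given by Proposition~\ref{propIsol} differ by at most $L+1$, so their points form a walk in one flat.

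\subsection{Presentations and Ends}

\begin{prop}\label{propFP}
$G$ is finitely presented.
\end{prop}

\begin{proof}
Call a loop $w$ \textit{isometric} if $d(g_i,g_j)=\min(|i-j|,\,|w|-|i-j|)$ for all $i,j$. Any other loop has a shortcut and is a consequence of two shorter loops. So it is enough to show that long isometric loops are consequences of loops of bounded length.

In an isometric loop, the interval $[C+1,\,|w|-C-1]$ is isolated. Proposition~\ref{propIsol} gives a walk in a flat. Its first and last points are at most $2(L+C+1)\leqslant4L$ letters apart along the cyclic word, so the walk closes up in the flat.

Represent each edge of the flat by a shortest word. Then $w$ differs from the closed walk by loops of length at most $8L$. By Lemma~\ref{lemFlats}, the closed walk is a consequence of cycles of the flat whose length is bounded independently of $w$.
\end{proof}

\begin{prop}\label{propEnd}
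If $G$ has one end, then $G$ is virtually $\bbZ^2$.
\end{prop}

\begin{proof}
Let $g_0=1,g_1,\ldots,g_n=g$ be a geodesic with $n\geqslant L+4C+2$. Set $I=[2C+1,\,n-2C-1]$, and let $V$ be the finite set of points within distance $C$ of some $g_i$ with $i\in I$.

We claim that $g_0$ lies in an infinite component of the Cayley graph minus $V$. As $G$ is infinite, a bi-infinite geodesic passes through $g_0$. Suppose that both of its halves meet $V$, at points $p$ and $q$ within distance $C$ of $g_i$ and $g_j$, with $i,j\in I$. Then
$$i+j-2C\leqslant d(p,g_0)+d(g_0,q)=d(p,q)\leqslant|i-j|+2C.$$
So $\min(i,j)\leqslant2C$, which is false. This proves the claim, and the same argument applies to $g_n$.

Since $G$ has one end, some path from $g_n$ to $g_0$ avoids $V$. Appending it to the geodesic gives a loop in which $I$ is isolated. By Proposition~\ref{propIsol}, we can write $g=a\,f\,b$ with $a,b\in B(L+2C+1)$, where $f$ is at most $n$ edges away from $1$ in a flat containing $1$. By Lemma~\ref{lemFlats}, $G$ has polynomial growth.

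By (R2) and Corollary~\ref{corNilp}, $G$ is virtually abelian. Its rank is at most two by Lemma~\ref{lemRank}, and at least two because it has one end.
\end{proof}

\subsection{The Characterization Theorems}
\label{subsecMain}

\begin{theorem}\label{thMain}
For a finitely generated group $G$, the following are equivalent.
\begin{enumerate}
\item The word problem of $G$ is a multiple context-free language of fan-out two.
\item $G$ is the fundamental group of a finite graph of groups whose edge groups are finite and whose vertex groups are finite or virtually $\bbZ^2$.
\item $G$ has a subgroup of finite index that is a free product of finitely many copies of $\bbZ$ and $\bbZ^2$.
\end{enumerate}
\end{theorem}

\begin{proof}
$1\Rightarrow2$. By Proposition~\ref{propFP}, (R3) applies to $G$. By (R1), the vertex groups have word problems of fan-out two. Those with no end are finite. The others are virtually $\bbZ^2$ by Proposition~\ref{propEnd}.

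$2\Rightarrow3$. In each vertex group, choose a normal free abelian subgroup of finite index. It meets the edge groups trivially. Factoring these subgroups out maps $G$ onto the fundamental group of a finite graph of finite groups, which has a free normal subgroup of finite index~\cite{Ser}. The preimage of that subgroup acts on the Bass--Serre tree of $G$ with finite quotient and trivial edge stabilizers. Its vertex stabilizers are trivial or isomorphic to $\bbZ^2$. So it is a free product of the required form.

$3\Rightarrow1$. The word problem of $\bbZ$ is context-free. We conclude by (R4) and (R1).
\end{proof}

\begin{theorem}\label{thTAG}
The word problem of a finitely generated group is a tree-adjoining language, or equivalently a linear indexed language, if and only if the group is virtually free.
\end{theorem}

\begin{proof}
A virtually free group has a context-free word problem~\cite{MS}. Conversely, let $G$ have a tree-adjoining word problem. If $G$ contained $\bbZ^2$, then sending $a,b,c$ to words for $(1,0)$, $(0,1)$ and $(-1,-1)$ would present MIX as an inverse homomorphic image of that word problem. This contradicts (R5). So the free product given by Theorem~\ref{thMain} has no factor $\bbZ^2$, and it is a free group.
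\end{proof}

\section{Conclusion}

Among word problems of groups, tree-adjoining grammars generate only the context-free ones, and general grammars of fan-out two add a single building block, $\bbZ^2$. In particular, these grammars do not generate the word problem of $F_2\times\bbZ$, of a closed hyperbolic surface group, of an infinite torsion group, or of any group that is not finitely presented.

We have not settled the question of Gilman and Shapiro for arbitrary indexed grammars, nor the classification in higher fan-out. Two steps of the proof depend essentially on having pairs. With longer tuples, independent replacements satisfy longer relations than the commutator of Lemma~\ref{lemComm}. Moreover, a child may contribute several components to a factor without lying entirely in it, which breaks the proof of Lemma~\ref{lemCF}. We expect that every group with a multiple context-free word problem is virtually a free product of free abelian groups. Proving it along these lines would require substitutes for those two lemmas.

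\end{document}
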